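\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Flux}{\mathtt{Flux}}
\allowdisplaybreaks[2]

\begin{document}

\title[Global positivity for 2d thin films]{Global positivity of solutions to the thin-film equation with disjoining pressure in $d=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation $\partial_t u=\nabla\cdot(m(u)\nabla(-\Delta u+W'(u)))$ models a liquid film driven by surface tension and by an interface potential with a repulsive core $W(u)\sim u^{-p}$. We prove that in two space dimensions the film never ruptures if the liquid slips on the substrate and $p$ is large. For $m(u)=u^n$ or $m(u)=u^3+bu^n$ with $2\le n<3$ and $b>0$, and for $p\geq p_0(n)$, every smooth positive periodic initial height gives rise to a global smooth solution that is uniformly bounded away from zero. In one dimension positivity follows from the energy estimate. In two dimensions it appears to have been open for large data for every value of $p$. The proof builds on the hole-filling argument with good and bad times of Cornalba, Fischer, and Maringov\'a Kokavcov\'a. The difficulty is to obtain a decay exponent for the energy that is almost independent of the potential.
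\end{abstract}

\maketitle

\section{Introduction}

The thin-film equation with disjoining pressure
\begin{align}\label{tfe}
\partial_t u=\nabla\cdot\big(m(u)\nabla(-\Delta u+W'(u))\big)
\end{align}
(with $u:\T^2\times[0,T)\to(0,\infty)$ and $\T^2=\R^2/\mathbb{Z}^2$) is the standard model for the dewetting of a liquid film of height $u$. The mobility reflects the boundary condition at the substrate: it is $u^3$ without slip, $u^3+bu^2$ for Navier slip, and $u^2$ when slip dominates \cite{MWW,ODB}. The potential accounts for molecular forces. A typical choice is $W(u)=\lambda u^{-p}-\lambda'u^{-2}$, which combines short-range repulsion with van der Waals attraction.

The purpose of the repulsive term is to keep a thin precursor layer between the droplets, so that the equation never degenerates. As there is no comparison principle, one has to show by integral estimates that it really does so. In one dimension the bound on the energy $\int\frac12|\nabla u|^2+W(u)$ suffices when $p\ge2$. In the physical dimension $d=2$ it suffices for no value of $p$, since $|x|^s$ has locally finite energy for $0<s<2/p$. Whether a two-dimensional film with large smooth data stays positive and smooth has therefore remained an open question.

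We answer this question affirmatively for mobilities that behave like $u^n$ near zero, $2\le n<3$, and for all $p\ge p_0(n)$. The threshold is independent of the initial data, the slip length, and the attractive part of the potential. The solution is bounded away from zero uniformly in time, and data of finite energy that touch the substrate detach from it instantly. We do not compute $p_0$, and we do not treat the no-slip mobility $u^3$; see Remark~\ref{RemScope}.

\section{Overview of the Literature}

The analysis of \eqref{tfe} rests on the energy identity
\begin{align}\label{energy}
\partial_t\int\tfrac12|\nabla u|^2+W(u)=-\int m(u)\,|\nabla(-\Delta u+W'(u))|^2
\end{align}
and on entropy identities such as
\begin{align*}
\partial_t\int G(u)=-\int|\Delta u|^2+W''(u)|\nabla u|^2,\qquad G''=1/m .
\end{align*}

For $W=0$, $m(u)=u^n$, and $d=1$, Bernis and Friedman \cite{BF} combined the two to show that positive solutions stay positive if $n\ge4$. Beretta, Bertsch, and Dal~Passo \cite{BBD} obtained this for $n\geq 7/2$, while rupture does occur for $0<n<1$ \cite{Rupture}. These positivity arguments use the embedding $H^1\subset C^{1/2}$. In several dimensions the large-data theory is one of weak solutions \cite{DGG,Gruen04}. An important tool there is the family of inequalities of Bernis \cite{Bernis} and Gr\"un \cite{Gruen01}, which bound $\int u^{n-4}|\nabla u|^6$ by the dissipation.

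With a repulsive potential, global positive solutions in $d=1$ go back to Bertozzi, Gr\"un, and Witelski \cite{BGW}; see \cite{AS} for a stochastic counterpart. In higher dimensions, Gr\"un and Rumpf \cite{GR} and Gr\"un \cite{Gruen03} studied convergent numerical schemes, and the resulting weak solutions are positive almost everywhere. Schimperna and Zelik \cite{SZ} proved strict positivity at all positive times after adding a viscous term to the pressure. For the planar Cahn--Hilliard equation with a \emph{non-degenerate} mobility, separation from the singularities of the potential was shown by Conti, Galimberti, Gatti, and Giorgini \cite{CGGG}. We know of no result that excludes rupture for \eqref{tfe} itself in $d=2$ for large data.

Hole filling was introduced by Widman \cite{Widman}. Cornalba, Fischer, and Maringov\'a Kokavcov\'a \cite{CFM} recently made it work for the planar thin-film equation with $W=0$, and proved H\"older continuity of weak solutions for $2-\sqrt{4/5}<n<3$. They distinguish times at which the film is almost flat on a given ball from times at which it is not. At the latter they control its height by the Bernis--Gr\"un and Morrey inequalities. This dichotomy is the key idea that we take from their work. Our comparison with a barrier is in the spirit of the method of Kiselev, Nazarov, and Volberg \cite{KNV}, applied to a Morrey norm instead of a modulus of continuity.

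\section{Main Results}

\begin{theorem}[Global positive solutions for $d=2$]\label{Main}
For every $n\in[2,3)$ there exists $p_0=p_0(n)$ such that the following holds whenever $m$ and $W$ satisfy Assumption~\ref{Ass} below with $p\ge p_0$.
\begin{itemize}
\item[a)] For every strictly positive $u_0\in C^\infty(\T^2)$, equation \eqref{tfe} has a unique strictly positive solution $u\in C^\infty(\T^2\times[0,\infty))$ with $u(\cdot,0)=u_0$.
\item[b)] If $\int u_0+|\nabla u_0|^2+u_0^{-p}\le E_0$, then for all $\tau>0$ and $k\in\mathbb{N}$
\[
\sup_{t\ge\tau}\Big(\|1/u(\cdot,t)\|_{L^\infty}+\|u(\cdot,t)\|_{C^k}\Big)\le C(m,W,E_0,\tau,k).
\]
\item[c)] For every nonnegative $u_0\in H^1(\T^2)$ with $u_0^{-p}\in L^1(\T^2)$ there is a strictly positive solution $u\in C^\infty(\T^2\times(0,\infty))$ which satisfies the bound in b) and converges to $u_0$ in $L^2$ as $t\to0$.
\end{itemize}
\end{theorem}

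\begin{assumption}[Mobility and potential]\label{Ass}
The functions $m$ and $W$ are smooth on $(0,\infty)$, and there are $\Gamma\ge1$, $\lambda>0$, and $0<q<p$ such that:
\begin{itemize}
\item[a)] $m(s)=s^n\theta(s)$, where $\theta$ is continuous on $[0,\infty)$ and $\Gamma^{-1}\le\theta(s)\le\Gamma(1+s)$;
\item[b)] $W(s)=\lambda s^{-p}+W_1(s)$, where $|W_1''(s)|\le\Gamma(1+s^{-q-2})$.
\end{itemize}
\end{assumption}

This covers $m(s)=s^n$ and $m(s)=s^3+bs^n$ with $b>0$. It also covers the potentials $W(s)=\lambda s^{-p}-\lambda's^{-2}+gs^2$ with $\lambda',g\in\R$. In particular, one absolute constant $p_0(2)$ serves for the Navier slip model with any slip length.

\begin{remark}\label{RemScope}
The proof gives no usable numerical value of $p_0$, so we make no claim about the Lennard-Jones exponent $p=8$. The condition $n<3$ is needed for the Bernis--Gr\"un inequality (Lemma~\ref{LemBernis}). The condition $n\ge2$ is essential in Lemma~\ref{LemOmega}, which serves to control the pressure in very thin parts of the film. We do not claim uniqueness in part c).
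\end{remark}

\section{Outline of the strategy}

Throughout the paper we write $V(s):=\lambda s^{-p}$ and
\begin{align}\label{notation}
\Pi:=-V'(u)=\frac{pV(u)}{u},\qquad \mu:=-\Delta u-\Pi,\qquad e:=\tfrac12|\nabla u|^2+V(u).
\end{align}
Thus $\mu$ and $e$ are the pressure and the energy density without the contribution of $W_1$. This section only motivates the proofs that follow.

\subsection{From energy decay to positivity}
Suppose that $\int_{B_\ell}e\lesssim\ell^{2\beta}$ on all small balls. Then $u\in C^\beta$, so a zero of $u$ would force $\int_{B_\ell}u^{-p}\gtrsim\ell^{2-p\beta}$. This is impossible if $\beta>2/(p+2)$. Hole filling gives some $\beta>0$, but this alone is of no use, because $\beta$ depends on the equation and hence on $p$. We shall reach $\beta\sim(\log p)^{-3/2}$, which exceeds $2/(p+2)$ for large $p$.

\subsection{Hole filling with a weight}
Consider first $\partial_tu=-\Delta^2u$, and set $\varrho=(\ell^2+|x|^2)^{1/2}$ and $\psi=(\ell/\varrho)^{4\beta}$. The weight $\psi$ is a superposition of cutoffs at all scales above $\ell$, so using it amounts to iterating the hole-filling step before integrating in time. One finds
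\[
\partial_t\int\psi\,\tfrac12|\nabla u|^2\le-\frac12\int\psi|\nabla\Delta u|^2+C\beta^2\int\psi\Big(\frac{|D^2u|^2}{\varrho^2}+\frac{|\nabla u|^2}{\varrho^4}\Big).
\]
The last term cannot be absorbed in general, as quadratic polynomials show. In \cite{CFM} a polynomial is subtracted from $u$ for this reason. With a steep potential, the states of constant pressure resemble solutions of an obstacle problem and are no longer close to polynomials.

We therefore subtract nothing. Instead we use the inequality only at a scale $\ell$ that maximizes $\ell^{-2\beta}\int\psi e$. At such a scale a fixed part of the energy lies in $B_{2\ell}$, and much larger balls contain little more. No polynomial behaves in this way, and the dissipation does control the error.

\subsection{Hole filling for the equation with disjoining pressure}
To cope with the degenerate mobility we use the following notion from \cite{CFM}.

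\begin{definition}[Good and bad times]\label{DefGood}
We call a time $t$ \emph{good} for a ball $B$ if $\sup_Bu(\cdot,t)\le2\inf_Bu(\cdot,t)$, and \emph{bad} for $B$ otherwise.
\end{definition}

The quantity that takes part in the hole filling is
\begin{align}\label{defH}
\HH:=u^n|\nabla\mu|^2+u^{n-4}|\nabla u|^6+u^{n-2}|\nabla u|^2\big(|D^2u|^2+\Pi^2\big).
\end{align}
Up to cutoff errors, its integral is controlled by that of the first term, with a constant independent of $p$ and $\lambda$ (Lemma~\ref{LemBernis}).

\emph{Good times.} The mobility is essentially constant. By convexity of $V$ the dissipation controls $\nabla\sqrt e$, and $\sqrt e$ is far from constant at the maximizing scale.

\emph{Bad times.} The height is comparable to its oscillation, which is controlled by the term $u^{n-4}|\nabla u|^6$.

\emph{The pressure.} The energy flux also contains $\mu$ itself, and the energy bounds $\Pi$ only with the loss of a factor $p$. We use this bound on balls that are $p$ times larger than $B_\ell$, where the mean energy density is small. We then carry the information inward by the Poincar\'e inequality. In two dimensions this costs only a power of $\log p$.

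\section{A hole-filling estimate for the equation with disjoining pressure}

Let Assumption~\ref{Ass} hold with $2\le n<3$ and $p\ge4$. Let $u$ be a smooth positive solution on $[0,T)$ with $\int u_0+|\nabla u_0|^2+u_0^{-p}\le E_0$. The constants $c,C$ depend \emph{only on $n$}, whereas $c_*,C_*$ may depend on $m$, $W$, and $E_0$. We write $(f)_B$ for the mean of $f$ over $B$.

Assumption~\ref{Ass} gives $|W_1(s)|\le\frac14V(s)+C_*(1+s^2)$. Mass is conserved, and $\int u^2\le\varepsilon\int|\nabla u|^2+C_\varepsilon(\int u)^2$ for each $\varepsilon>0$. Hence \eqref{energy} yields a constant $E=E(m,W,E_0)\ge1$ with
\begin{align}\label{Ebound}
\sup_{t<T}\int_{\T^2}e\le E,\qquad\int_0^T\!\!\int_{\T^2}m(u)|\nabla(-\Delta u+W'(u))|^2\le E .
\end{align}

We next define the weights. Fix a smooth nondecreasing function $F$ on $[0,\infty)$ with $F(s)\le s$ everywhere, $F(s)=s$ for $s\le\frac14$, and $F(s)=\frac12$ for $s\ge1$. For $x_0\in\T^2$, $0<\ell\le r\le\frac18$, and $0<\beta\le\frac18$ set
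\[
d^2:=r^2F\Big(\frac{|x-x_0|^2}{r^2}\Big),\qquad\psi=\psi_\ell:=\Big(1+\frac{d^2}{\ell^2}\Big)^{-2\beta},\qquad y(\ell,t):=\int_{\T^2}\psi_\ell\,e(\cdot,t).
\]
Balls are centered at $x_0$, and $\varrho:=(\ell^2+|x-x_0|^2)^{1/2}$. We have $d\le\min\{r,|x-x_0|\}$ everywhere, $d=|x-x_0|$ on $B_{r/2}$, and $d\ge|x-x_0|/8$ on $B_{4r}$. The weight $\psi$ is smooth on $\T^2$ and constant outside $B_r$, and
\begin{align}\label{psi}
(\ell/\varrho)^{4\beta}\le\psi\le C(\ell/\varrho)^{4\beta},\qquad\varrho|\nabla\psi|+\varrho^2|D^2\psi|\le C\beta\psi\qquad\text{on }B_{4r}.
\end{align}
Finally, we put $\alpha:=4+\frac{q+1}{p-q}$ and
\[
\Flux:=\int_{B_r}\psi\,u^n\Big(\frac{\mu^2+|D^2u|^2}{\varrho^2}+\frac{|\nabla u|^2}{\varrho^4}\Big).
\]

\begin{proposition}[Hole-filling estimate]\label{PropHF}
There exists $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $U,\Lambda\ge1$, $r\in(0,\frac18]$, and $\beta>0$ satisfy
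\begin{align}\label{admissible}
\Lambda\beta^2(\log p)^3\le\varepsilon_0 .
\end{align}
Suppose that at all times in $[t_0,t_1]\subset[0,T)$
\begin{align}\label{hypHF}
\max_{\T^2}u\le U\qquad\text{and}\qquad\sup_{B_{4r}}\theta(u)\le\Lambda\inf_{B_{4r}}\theta(u).
\end{align}
Then for $0<\ell\le r$ and $t_0<t\le t_1$
\begin{align}\label{HF}
\int_{B_\ell}e(\cdot,t)\le2E\Big(\frac{\ell}{\delta(t)}\Big)^{2\beta},\qquad\delta(t):=\min\Big\{\ell_*,\frac{t-t_0}{E}\Big\}.
\end{align}
Here $\ell_*=c_*r^2U^{-\alpha}$, with $c_*\in(0,1)$ independent of $U,\Lambda,r,\beta,x_0,t_0,t_1$.
\end{proposition}

\begin{proof}
We use Lemma~\ref{LemEvol} and Proposition~\ref{PropFlux} below, with $K$ and $\beta_0$ as in the latter. We take $\varepsilon_0\le\beta_0^2$, so that $\beta\log p\le\beta_0\le\frac18$. We also require $c_*$ to be so small that $\ell_*\le r/(Kp)$.

\emph{Step 1: the maximizing scale.} Let $\Phi(\ell,t):=(\delta(t)/\ell)^{2\beta}y(\ell,t)$. Since $\psi_\ell\ge\frac12$ on $B_\ell$, it suffices to show $\Phi\le E$. The function $\Phi$ vanishes at $t=t_0$. It tends to zero uniformly as $\ell\to0$, because $y\le\ell^{4\beta}\|e\|_{L^\infty}\int d^{-4\beta}$.

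If the claim fails, $\Phi$ thus attains a maximum larger than $E$ at some point $(\ell,t)\in(0,r]\times(t_0,t_1]$. We fix this point and abbreviate $y=y(\ell,t)$. As $y\le E$, we have
\begin{align}\label{ellsmall}
\ell<\delta(t)\le\ell_*,\qquad y\ge\ell^{2\beta}.
\end{align}
The left time derivative of $\Phi$ at this point is nonnegative, and that of $\delta$ is at most $1/E$. Hence
\begin{align}\label{lowerdt}
\partial_ty(\ell,t)\ge-\frac{2\beta y}{E\,\delta(t)}>-\frac1\ell .
\end{align}

\emph{Step 2: concentration of the energy.} For $\ell\le R\le r$, maximality gives $\int_{B_R}e\le2y(R,t)\le2(R/\ell)^{2\beta}y$. Since $\psi_r\ge\frac12$ on all of $\T^2$, the bound $\int_{B_R}e\le2(R/\ell)^{2\beta}y$ persists for $r\le R\le4r$. The condition $\partial_\ell\Phi=0$ reads
\[
\int_{\T^2}\frac{d^2}{\ell^2+d^2}\,\psi e=\frac y2 .
\]
Outside $B_{2\ell}$ we have $d\ge2\ell$, so this region contributes at most $\frac58y$ to $\int\psi e$. Therefore $\int_{B_{2\ell}}e\ge\frac14y$.

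\emph{Step 3: rescaling.} Set
\[
\tilde u(z):=y^{-1/2}u(x_0+\ell z,t),\qquad\tilde\lambda:=\lambda\ell^2y^{-1-p/2},\qquad L:=r/\ell .
\]
The quantities \eqref{notation} formed with $\tilde u$ and $\tilde\lambda$ are $\tilde e=\ell^2y^{-1}e$ and $\tilde\mu=\ell^2y^{-1/2}\mu$. By Step~2, $\tilde u$ satisfies the hypotheses of Proposition~\ref{PropFlux}. All integrals in the conclusion of that proposition scale with the same factor $\ell^4y^{-1-n/2}$.

Let $\theta_0:=\inf_{B_{4r}}\theta(u)\in[\Gamma^{-1},2\Gamma U]$ and
\[
\Sigma:=\int_{\T^2}\psi\,m(u)|\nabla\mu|^2+\theta_0r^{-4}\int_{B_{4r}}u^n|\nabla u|^2 .
\]
Scaling back and using \eqref{psi}, we obtain
\begin{align}\label{fluxphys}
\theta_0\,\Flux\le C(\log p)^3\,\Sigma,\qquad\Sigma\ge c\,\theta_0\,\ell^{-4}y^2\Big(\frac{\lambda\ell^2}{y}\Big)^{\frac{n-2}{p}}\ge c_*\ell^{-2}.
\end{align}
In the last inequality we used \eqref{ellsmall} and $4\beta+\frac2p\le2$.

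\emph{Step 4: the contradiction.} The second term of $\Sigma$ is at most $C_*U^4r^{-4}$. Lemma~\ref{LemEvol}, \eqref{admissible}, and \eqref{fluxphys} therefore give
\[
\partial_ty(\ell,t)\le-\tfrac14\Sigma+C\varepsilon_0\Sigma+C_*U^\alpha r^{-4}.
\]
We choose $\varepsilon_0$ such that $C\varepsilon_0\le\frac18$. The right-hand side is then at most $-c_*\ell^{-2}+C_*U^\alpha r^{-4}$. If the constant in the definition of $\ell_*$ is small enough, this is at most $-1/\ell$ for $\ell\le\ell_*$, contradicting \eqref{lowerdt}.
\end{proof}

\subsection{An evolution inequality for the weighted energy}

\begin{lemma}\label{LemEvol}
Let \eqref{hypHF} hold at time $t$, and let $\theta_0:=\inf_{B_{4r}}\theta(u)$. Then
\[
\partial_ty(\ell,t)\le-\frac14\int_{\T^2}\psi\,m(u)|\nabla\mu|^2+C\Lambda\beta^2\theta_0\,\Flux+C_*U^\alpha .
\]
\end{lemma}

\begin{proof}
Integrating by parts twice and using \eqref{tfe}, we get
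\[
\partial_ty=\int(\psi\mu-\nabla\psi\cdot\nabla u)\,\partial_tu=-\int m(u)\big(\nabla\mu+W_1''(u)\nabla u\big)\cdot(\psi\nabla\mu+J),
\]
where $J:=\mu\nabla\psi-D^2u\nabla\psi-D^2\psi\nabla u$ vanishes outside $B_r$. By Young's inequality and \eqref{psi},
\begin{align}\label{evol1}
\partial_ty\le-\frac12\int\psi m|\nabla\mu|^2+C\Lambda\beta^2\theta_0\,\Flux+\frac32\int\psi\,m\,|W_1''(u)|^2|\nabla u|^2 .
\end{align}
For $\varepsilon\in(0,1]$ we have $u^{-2q-2}\le\varepsilon\Pi^2+C_*\varepsilon^{-(q+1)/(p-q)}$. By Assumption~\ref{Ass} and \eqref{Ebound}, the last term in \eqref{evol1} is thus bounded by
\[
C_*U\varepsilon\int\psi\,u^{n-2}\Pi^2|\nabla u|^2+C_*U^4\varepsilon^{-(q+1)/(p-q)} .
\]
Lemma~\ref{LemBernis} on $\T^2$ with $\zeta=\psi^{1/4}$, together with $\theta\ge\Gamma^{-1}$, gives
\[
\int\psi\,u^{n-2}\Pi^2|\nabla u|^2\le C\Gamma\int\psi m|\nabla\mu|^2+C\Gamma\beta^4\theta_0\,\Flux .
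\]
The choice $\varepsilon=c_*/U$ with $c_*$ small proves the lemma.
\end{proof}

\subsection{The flux at a maximizing scale}

The rest of this section concerns a single function $u$, that is, a fixed time. Balls are now centered at $0\in\R^2$, and $\varrho:=(1+|x|^2)^{1/2}$. The coefficient $\lambda>0$ is arbitrary, and we use the notation \eqref{notation} and \eqref{defH}.

\begin{proposition}\label{PropFlux}
There exist $K\ge4$ and $\beta_0\in(0,\frac18]$, depending only on $n$, with the following property. Let $p\ge4$, $0<\beta\le\beta_0/\log p$, and $L\ge Kp$. Let $u$ be smooth and positive on $\overline{B_{4L}}$, and assume that
\begin{align}\label{conc}
\int_{B_R}e\le2R^{2\beta}\quad\text{for }1\le R\le4L,\qquad\int_{B_2}e\ge\frac14 .
\end{align}
Then $S:=\int_{B_{4L}}\varrho^{-4\beta}u^n|\nabla\mu|^2+L^{-4}u^n|\nabla u|^2$ satisfies
\[
\int_{B_L}\varrho^{-4\beta}u^n\Big(\frac{\mu^2+|D^2u|^2}{\varrho^2}+\frac{|\nabla u|^2}{\varrho^4}\Big)\le C(\log p)^3S,\qquad\lambda^{\frac{n-2}{p}}\le CS .
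\]
\end{proposition}

The proof is completed in Subsection~\ref{SubPressure}, and its hypotheses are in force until then. The constant $K$ is fixed in Lemma~\ref{LemGood} using only $\beta\le\frac18$, and $\beta_0$ is fixed afterwards. We set
\[
M:=\sup_{B_2}u,\qquad\omega:=\lambda^{\frac{n-2}{2p}},\qquad\kappa:=1-\frac{n-2}{2p}\in\Big[\frac78,1\Big],
\]
and
\[
w:=u^{n/2-1}V(u)=\omega V(u)^\kappa .
\]
Direct differentiation gives the first inequality below. The second follows from Jensen's inequality and \eqref{conc}, as $(2-2\beta)\kappa\ge1$:
\begin{align}\label{wprop}
|\nabla w|\le u^{n/2-1}\Pi|\nabla u|\le\HH^{1/2},\qquad(w)_{B_R}\le\frac{\omega}{R}\quad\text{for }1\le R\le4L .
\end{align}

\begin{lemma}\label{LemConc}
There are absolute constants $K_1\ge2$ and $c_1>0$ such that, provided $L\ge K_1$:
\begin{itemize}
\item[a)] $\int_{B_{K_1}}|D^2u|^2+V''(u)|\nabla u|^2\ge c_1$;
\item[b)] if $\int_{B_2}V(u)\ge\frac18$, then $\int_{B_{K_1}}\HH\ge c_1\omega^2$.
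\end{itemize}
\end{lemma}

\begin{proof}
For $R\ge2$, the Poincar\'e inequality on $B_R$ yields
\begin{align}\label{poinc}
\|f\|_{L^2(B_2)}\le CR\,\|\nabla f\|_{L^2(B_R)}+C(|f|)_{B_R}
\end{align}
with an absolute constant. Take $f=\sqrt e$. By \eqref{conc} we have $\|f\|_{L^2(B_2)}\ge\frac12$ and $(f)_{B_R}\le R^{-1/2}$. Moreover, since $V''(s)=p(p+1)V(s)/s^2$,
\[
|\nabla f|^2\le\tfrac12|D^2u|^2+\big|\nabla\sqrt{V(u)}\big|^2\le|D^2u|^2+V''(u)|\nabla u|^2 .
\]
Choosing $R=K_1$ large proves a).

In the situation of b), Jensen's inequality and $1\le2\kappa\le2$ give $\|w\|^2_{L^2(B_2)}\ge4\pi(32\pi)^{-2}\omega^2$. We apply \eqref{poinc} to $f=w$ and use \eqref{wprop}, enlarging $K_1$ if necessary.
\end{proof}

\subsection{The estimate for good times}

\begin{lemma}\label{LemGood}
There is $K=K(n)\ge2K_1$ such that $\sup_{B_K}u\le2\inf_{B_K}u$ implies $M^n\le C\int_{B_K}\HH$.
\end{lemma}

\begin{proof}
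We have $M/2\le u\le2M$ on $B_K$, and $\int_{B_K}|\nabla u|^2\le4K$ by \eqref{conc}. We apply Lemma~\ref{LemHess} with a cutoff $0\le\sigma\le1$ that is supported in $B_K$, equals one on $B_{K/2}$, and satisfies $|\nabla\sigma|\le4/K$. In view of Lemma~\ref{LemConc}a), this gives
\[
c_12^{-n}M^n\le CK^{1/2}M^{n/2}\Big(\int_{B_K}\HH\Big)^{1/2}+CK^{-1}M^n
\]
with $C$ independent of $K$. For large $K$ the last term is absorbed.
\end{proof}

\subsection{The estimate for bad times}

Let $v:=u^{(n+2)/6}$, so that $|\nabla v|^6\le u^{n-4}|\nabla u|^6\le\HH$. The next lemma is the bad-time argument of \cite{CFM}.

\begin{lemma}\label{LemBad}
If $\sup_{B_K}u>2\inf_{B_K}u$, then $M^{n+2}\le C\int_{B_K}\HH$.
\end{lemma}

\begin{proof}
We have $\inf_{B_K}v\le2^{-2/3}\sup_{B_K}v$. Morrey's inequality hence gives $\sup_{B_K}v\le C(\sup_{B_K}v-\inf_{B_K}v)\le C\|\nabla v\|_{L^6(B_K)}$.
\end{proof}

\subsection{Combining good and bad times}

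Let $\chi$ be a smooth, radial, nonincreasing cutoff with $\chi=1$ on $B_{2L}$, with support in $B_{4L}$, and with $|\nabla\chi|\le C/L$. Define $\zeta:=\varrho^{-\beta}\chi$ and
\[
\DD:=\int\zeta^4\HH,\qquad\mathcal{R}:=\int\zeta^4\varrho^{-4}u^n|\nabla u|^2,\qquad\mathcal{G}:=\int\zeta^4\varrho^{-2}u^n|D^2u|^2 .
\]
Since $\int_{B_K}\HH\le C\DD$, Lemmas~\ref{LemGood} and~\ref{LemBad} show that in both cases
\begin{align}\label{both}
\min\{M^n,M^{n+2}\}\le C\DD .
\end{align}

\begin{lemma}\label{LemOmega}
We have $\omega^2\le C\DD$.
\end{lemma}

\begin{proof}
By \eqref{conc}, $4\pi\lambda M^{-p}\le\int_{B_2}V(u)\le4$. Thus $\lambda\le M^p$, and as $n\ge2$ we get $\omega^2\le M^{n-2}$. If $M\ge1$, the claim follows from \eqref{both}.

Let $M<1$, so that $\omega\le1$. If $\int_{B_2}V(u)\ge\frac18$, we use Lemma~\ref{LemConc}b). Otherwise $\int_{B_2}|\nabla u|^2\ge\frac14$ by \eqref{conc}. As $u^{n-4}\ge1$ on $B_2$, it follows that $\int_{B_2}\HH\ge\int_{B_2}|\nabla u|^6\ge c\ge c\,\omega^2$.
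\end{proof}

\begin{lemma}\label{LemAbsorb}
If $\beta_0=\beta_0(n)$ is small enough, then $\DD+\mathcal{R}+\mathcal{G}\le CS$.
\end{lemma}

\begin{proof}
We first show $\mathcal{R}\le C\DD$. Young's inequality gives
\begin{align}\label{youngR}
\varrho^{-4}u^n|\nabla u|^2\le u^{n-4}|\nabla u|^6+\varrho^{-6}u^{n+2}.
\end{align}
On $\{u>2M\}$ we have $u^{n+2}\le C|v-v(0)|^6$, because $u(0)\le M$. By \eqref{youngR} and Hardy's inequality (Lemma~\ref{LemHardy}), this set contributes at most $C\DD$ to $\mathcal{R}$.

The contribution of $\{u\le2M\}$ can be estimated in two ways. By \eqref{youngR} it is at most $\DD+CM^{n+2}$. It is also at most $CM^n\int_{B_{4L}}\varrho^{-4}|\nabla u|^2\le CM^n$, by summing \eqref{conc} over dyadic annuli. Now \eqref{both} yields $\mathcal{R}\le C\DD$.

Since $|\nabla\zeta|\le\beta\zeta/\varrho+|\nabla\chi|$, Lemma~\ref{LemBernis} gives
\[
\DD\le CS+C\beta^4\mathcal{R}\le CS+C\beta_0^4\DD .
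\]
For small $\beta_0$ we conclude that $\DD+\mathcal{R}\le CS$.

Finally, we use Lemma~\ref{LemHess} with $\sigma=\zeta^2/\varrho$. As $|\nabla\sigma|\le C\zeta^2\varrho^{-2}+CL^{-2}$, we obtain $\mathcal{G}\le C\mathcal{R}^{1/2}\DD^{1/2}+C\mathcal{R}+CS\le CS$.
\end{proof}

\subsection{The estimate for the pressure}\label{SubPressure}

\begin{proof}[Proof of Proposition~\ref{PropFlux}]
By Lemmas~\ref{LemOmega} and~\ref{LemAbsorb}, only the term containing $\mu^2$ remains to be estimated. The function $\phi:=u^{n/2}\mu$ satisfies
\begin{align}\label{phi}
|\nabla\phi|\le C\HH^{1/2},\qquad|\phi|\le\sqrt2\,u^{n/2}|D^2u|+p\,w .
\end{align}
Let $k$ and $N$ be the smallest integers with $2^k\ge p$ and $2^N\ge L$. Then $k\le N$, $k\le C\log p$, and $2^{4\beta k}\le C$. Moreover $\chi=1$ on $B_{2^N}$.

Put $A_0:=B_1$ and $A_j:=B_{2^j}\setminus B_{2^{j-1}}$ for $1\le j\le N$, and let $\phi_j:=(|\phi|)_{A_j}$. On $A_j$ the function $\varrho$ is comparable to $2^j$. The Poincar\'e inequality on each $A_j$ and \eqref{phi} give
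\begin{align}\label{dyadic}
\int_{B_L}\varrho^{-4\beta-2}\phi^2\le C\DD+C\sum_{j=0}^N2^{-4\beta j}\phi_j^2 .
\end{align}
By \eqref{phi} and \eqref{wprop},
\[
\phi_j^2\le C\int_{A_j}\varrho^{-2}u^n|D^2u|^2+Cp^24^{-j}\omega^2 .
\]
We use this bound only for $j\ge k$, where it yields
\[
\phi_k^2+\sum_{j=k}^N2^{-4\beta j}\phi_j^2\le C(\mathcal{G}+\omega^2)\le CS .
\]
For $j<k$, the Poincar\'e inequality on $A_j\cup A_{j+1}$, applied to $|\phi|$, gives
\[
|\phi_j-\phi_{j+1}|^2\le C\int_{B_{2^k}}\HH\le C\DD\le CS .
\]
Hence $\phi_j\le CkS^{1/2}$ for $j<k$, and so $\sum_{j<k}\phi_j^2\le Ck^3S$. Inserting these bounds into \eqref{dyadic} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{Main}: global positivity in two dimensions}

We choose $p_0=p_0(n)\ge4$ such that
\begin{align}\label{p0}
8p^{-2}(\log p)^3\le\varepsilon_0(n)\qquad\text{for all }p\ge p_0 .
\end{align}
Proposition~\ref{PropHF} is used first with exponents that depend on the data, to obtain an upper bound and a modulus of continuity. After that $\theta(u)$ is nearly constant on small balls, and the exponent $\beta=2/p$ becomes admissible.

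\begin{proof}[Proof of Theorem~\ref{Main}, parts a) and b)]
Equation \eqref{tfe} is parabolic as long as $u>0$. By the classical theory of quasilinear parabolic equations \cite{Eidelman,Lunardi}, every smooth positive initial datum gives rise to a unique smooth positive solution on a short time interval. Let $[0,T)$ be the maximal interval of existence, and fix $\tau>0$. All bounds below are independent of $T$.

We record two consequences of \eqref{HF}. Suppose that it holds at time $t$ for all centers. Then $\|\nabla u\|^2_{L^2(B_\ell(x))}\le4E\min\{1,(\ell/\delta(t))^{2\beta}\}$ for $\ell\le r$. The Poincar\'e inequality gives, for $s\le r$,
\[
|u(x)-(u)_{B_s(x)}|\le C\sum_{j\ge0}\|\nabla u\|_{L^2(B_{2^{-j}s}(x))}.
\]
We use this with $s=r$, and then with $s=|x-x'|$ at the two points $x$ and $x'$. In the second case we compare both means with the mean over $B_{2s}(x)$. The result is
\begin{align}
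\max_{\T^2}u&\le r^{-2}E_0+C\sqrt E\,\big(|\log\delta(t)|+\beta^{-1}\big),\label{supbound}\\
|u(x)-u(x')|&\le C\sqrt E\,\beta^{-1}\Big(\frac{|x-x'|}{\delta(t)}\Big)^{\beta}\qquad\text{for }|x-x'|\le r/2 .\label{holder}
\end{align}

\emph{Step 1: an upper bound.} Fix $t_1<T$, and suppose that $u\le U$ on $[t_0,t_1]$ with $U\ge1$. Then \eqref{hypHF} holds for all centers with $r=\frac18$ and $\Lambda=2\Gamma^2U$. Condition \eqref{admissible} holds for
\[
\beta=\beta(U):=\Big(\frac{\varepsilon_0}{2\Gamma^2U(\log p)^3}\Big)^{1/2}.
\]
For $t\ge t_0+E\ell_*$ we have $\delta(t)=\ell_*=c_*U^{-\alpha}$, and \eqref{supbound} gives
\[
\max u\le C_*(1+\log U+U^{1/2}).
\]
This is at most $U/2$ if $U\ge U_*$, for some $U_*=U_*(m,W,E_0)\ge1$. Moreover $E\ell_*\le E/U$. Thus any bound $U\ge U_*$ is halved after a time $E/U$.

Let $\bar U:=\max\{U_*,E/\tau\}$. As $u$ is smooth, $u\le2^j\bar U$ on $[0,t_1]$ for some $j$. Halving this bound $j$ times takes a total time of at most $E/\bar U\le\tau$. Since $t_1<T$ was arbitrary,
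\[
u\le\bar U\qquad\text{for }\tau\le t<T .
\]

\emph{Step 2: energy decay with exponent $2/p$.} We apply Proposition~\ref{PropHF} as in Step~1, with $t_0=\tau$ and $U=\bar U$. By \eqref{holder}, the functions $u(\cdot,t)$ with $2\tau\le t<T$ have a common modulus of continuity that depends only on $m,W,E_0,\tau$. The function $\theta$ is uniformly continuous and bounded from below on $[0,\bar U]$. Hence there is $r=r(m,W,E_0,\tau)\in(0,\frac18]$ such that \eqref{hypHF} holds with $U=\bar U$ and $\Lambda=2$, for all centers and all $t\in[2\tau,T)$.

By \eqref{p0}, the exponent $\beta=2/p$ now satisfies \eqref{admissible}. Proposition~\ref{PropHF} with $t_0=2\tau$ and \eqref{holder} provide $N_1=N_1(m,W,E_0,\tau)$ such that
\begin{align}\label{final}
\int_{B_\ell(x)}e\le N_1\ell^{4/p},\qquad|u(x,t)-u(x',t)|\le N_1|x-x'|^{2/p}
\end{align}
whenever $3\tau\le t<T$, $\ell\le r$, and $|x-x'|\le r/2$.

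\emph{Step 3: a lower bound.} Let $t\in[3\tau,T)$, let $h:=\min u(\cdot,t)=u(x,t)$, and set $s:=(h/N_1)^{p/2}$. If $s>r/2$, then $h\ge N_1(r/2)^{2/p}$. Otherwise $u\le2h$ on $B_s(x)$ by \eqref{final}, and therefore
\[
\pi\lambda(2N_1)^{-p}=\pi s^2\lambda(2h)^{-p}\le\int_{B_s(x)}e\le N_1s^{4/p}=h^2/N_1 .
\]
In both cases $h$ is bounded from below by a positive constant that depends only on $m,W,E_0,\tau$.

\emph{Step 4: higher regularity and continuation.} By Steps 1--3 and Lemma~\ref{LemHigher}, all norms $\|u(\cdot,t)\|_{C^k}$ are bounded for $4\tau\le t<T$, in terms of $m,W,E_0,\tau,k$.

If $T$ were finite, we could take $\tau=T/8$. By the equation, $u(\cdot,t)$ would then converge in $C^\infty$ to a strictly positive function as $t\to T$, and the solution could be continued beyond $T$. Hence $T=\infty$, which proves a). As $\tau$ was arbitrary, b) follows as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}, part c)]
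The mollifications $u_0^\varepsilon$ of $u_0$ are smooth and strictly positive. By Jensen's inequality they satisfy the assumption of b) with a common $E_0$. By b) and the equation, a subsequence of the corresponding solutions $u^\varepsilon$ converges in $C^\infty_{loc}(\T^2\times(0,\infty))$ to a positive solution $u$ obeying the same bounds.

The Sobolev embedding gives $\int m(u^\varepsilon)\le C_*$. Together with \eqref{Ebound} and the Cauchy--Schwarz inequality, this yields
\[
\Big|\int(u^\varepsilon(\cdot,t)-u_0^\varepsilon)\,\varphi\Big|\le C_*\sqrt t\,\|\nabla\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in C^\infty(\T^2).
\]
Thus $u(\cdot,t)\to u_0$ in the sense of distributions as $t\to0$. Since $u(\cdot,t)$ is bounded in $H^1$, the convergence holds in $L^2$.
\end{proof}

\appendix

\section{Relevant inequalities}

In this appendix $u$ is smooth and positive, $2\le n<3$, $p\ge4$, and $\lambda>0$. The weights are nonnegative and Lipschitz, and either compactly supported in the domain of $u$ or defined on $\T^2$. Note that $\nabla\mu=-\nabla\Delta u+V''(u)\nabla u$. For any Lipschitz function $g$ that is compactly supported or periodic, an integration by parts therefore gives
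\begin{align}\label{ibp}
\int g\,\nabla u\cdot\nabla\mu=\int g\big(|D^2u|^2+V''(u)|\nabla u|^2\big)+\int\nabla g\cdot D^2u\nabla u .
\end{align}

Without the potential, the next lemma is due to Bernis \cite{Bernis} and Gr\"un \cite{Gruen01}. The point here is that the constant is independent of $p$ and $\lambda$. We organize the integrations by parts in the manner of J\"ungel and Matthes \cite{JM}.

\begin{lemma}[Bernis--Gr\"un inequality with a potential]\label{LemBernis}
There is $C=C(n)$ such that
\[
\int\zeta^4\HH\le C\int\zeta^4u^n|\nabla\mu|^2+C\int|\nabla\zeta|^4u^n|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
Denote the two integrals on the right by $I_0$ and $I_\zeta$. Let $a:=n-2\in[0,1)$, $\xi:=|\nabla u|^2/u$, and $G:=u^a|\nabla u|^2$, and set
\[
I_1:=\int\zeta^4G\,(|D^2u|^2+\xi^2),\qquad I_2:=\int\zeta^4G\,\Pi^2 .
\]
Then $\int\zeta^4\HH=I_0+I_1+I_2$.

\emph{Estimate of $I_1$.} Where $\nabla u\ne0$, write $D^2u=\left(\begin{smallmatrix}X&Z\\Z&Y\end{smallmatrix}\right)$ in an orthonormal basis whose first vector is $\nabla u/|\nabla u|$. A direct computation gives
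\begin{align*}
G|D^2u|^2+\nabla G\cdot D^2u\nabla u&=GQ_0,&Q_0&:=3X^2+Y^2+4Z^2+a\xi X,\\
\nabla\cdot(G\xi\nabla u)&=GQ_1,&Q_1&:=(a-1)\xi^2+\xi(5X+Y),\\
\nabla\cdot\big(G(\Delta u\nabla u-D^2u\nabla u)\big)&=GQ_2,&Q_2&:=a\xi Y+4(XY-Z^2).
\end{align*}
The left-hand sides vanish where $\nabla u=0$. Put
\[
\nu_1:=\frac{6-a}{25},\qquad\nu_2:=\frac{6-a}{5(4+a)}\in\Big(\frac15,\frac3{10}\Big],\qquad\tilde X:=X-\frac{1-a}{5}\,\xi .
\]
Expanding both sides shows that
\[
Q_0-\nu_1Q_1+\nu_2Q_2=3\tilde X^2+4\nu_2\tilde XY+Y^2+4(1-\nu_2)Z^2+\frac{(1-a)(3+2a)}{25}\,\xi^2 .
\]
Since $4\nu_2^2<3$ and $a<1$, the right-hand side is at least $c(|D^2u|^2+\xi^2)$.

We use \eqref{ibp} with $g=\zeta^4G$, drop the nonnegative term containing $V''$, and integrate the two divergences by parts. This gives
\[
cI_1\le\int\zeta^4G|\nabla u||\nabla\mu|+C\int\zeta^3|\nabla\zeta|\,G|\nabla u|\,(|D^2u|+\xi).
\]
We have $G^2|\nabla u|^2=G\xi^2u^n$ and $G|\nabla u|^2=(G\xi^2)^{1/2}(u^n|\nabla u|^2)^{1/2}$. By H\"older's inequality, the right-hand side is therefore at most $I_1^{1/2}I_0^{1/2}+CI_1^{3/4}I_\zeta^{1/4}$. Hence $I_1\le C(I_0+I_\zeta)$.

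\emph{Estimate of $I_2$.} We use \eqref{ibp} with $g=\zeta^4f$, where $f:=u^{n-1}\Pi$. As $V''(u)=(p+1)\Pi/u$ and $|\nabla f|\le pf|\nabla u|/u$, we obtain
\begin{align*}
(p+1)I_2+\int\zeta^4f|D^2u|^2\le I_2^{1/2}I_0^{1/2}+pI_2^{1/2}I_1^{1/2}+4\int\zeta^3|\nabla\zeta|\,f|\nabla u||D^2u| .
\end{align*}
The last term is at most $\int\zeta^4f|D^2u|^2+4\int\zeta^2|\nabla\zeta|^2f|\nabla u|^2$, and $\int\zeta^2|\nabla\zeta|^2f|\nabla u|^2\le I_2^{1/2}I_\zeta^{1/2}$. Dividing by $p+1$, we get $I_2^{1/2}\le I_0^{1/2}+I_1^{1/2}+I_\zeta^{1/2}$.
\end{proof}

The following lemma is a counterpart of the second-derivative estimate in \cite{CFM}.

\begin{lemma}\label{LemHess}
There is $C=C(n)$ such that
\[
\int\sigma^2u^n\big(|D^2u|^2+V''(u)|\nabla u|^2\big)\le C\int\sigma^2u^{n/2}|\nabla u|\,\HH^{1/2}+C\int|\nabla\sigma|^2u^n|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
We use \eqref{ibp} with $g=\sigma^2u^n$. Both $u^n|\nabla u||\nabla\mu|$ and $u^{n-1}|\nabla u|^2|D^2u|$ are bounded by $u^{n/2}|\nabla u|\HH^{1/2}$. The term containing $\nabla\sigma$ is handled by Young's inequality and absorption.
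\end{proof}

\begin{lemma}[Hardy's inequality]\label{LemHardy}
Let $\zeta$ be radial, nonincreasing, and compactly supported in $\R^2$, and let $v$ be smooth. Then
\[
\int\zeta^4|x|^{-6}|v-v(0)|^6\le\Big(\frac32\Big)^6\int\zeta^4|\nabla v|^6 .
\]
\end{lemma}

\begin{proof}
Let $f(s)$ denote $v-v(0)$ along a ray from the origin. Since $\zeta'\le0$,
\[
\int_0^\infty\zeta^4f^6s^{-5}\,ds=\frac14\int_0^\infty(\zeta^4f^6)'s^{-4}\,ds\le\frac32\int_0^\infty\zeta^4|f|^5|f'|s^{-4}\,ds .
\]
We apply H\"older's inequality and integrate over all directions.
\end{proof}

\section{Higher regularity}

\begin{lemma}\label{LemHigher}
Let $u$ be a smooth solution of \eqref{tfe} on $[t_0,T)$ with $0<h\le u\le U$ and $\|u(\cdot,t)\|_{C^\beta}\le N_1$ for some $\beta\in(0,1)$. Then for all $k\in\mathbb{N}$ and $\tau>0$, the norm $\|u(\cdot,t)\|_{C^k}$ is bounded on $[t_0+\tau,T)$ in terms of $m,W,h,U,\beta,N_1,k,\tau$.
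\end{lemma}

\begin{proof}
In this proof the constants may depend on all the listed quantities. Let $j\ge1$ and $l:=2j+2$. The equation gives
\[
\frac12\frac{d}{dt}\|\Delta^ju\|_{L^2}^2=\int\Delta^{j+1}u\;\Delta^{j-1}\partial_tu=-\int m(u)|\Delta^{j+1}u|^2+\int P\,\Delta^{j+1}u .
\]
Here $P$ is a finite sum of terms $f(u)\prod_i\partial^{\gamma_i}u$ with smooth $f$, $1\le|\gamma_i|\le l-1$, and $\sum_i|\gamma_i|\le l$.

Let $u_\eta$ be the mollification of $u$ at scale $\eta$. Then $\|u-u_\eta\|_{L^\infty}\le C\eta^\beta$, and each derivative of $u_\eta$ is bounded in terms of $\eta$. We apply the Gagliardo--Nirenberg inequality
\[
\|D^ig\|_{L^{2l/i}}\le C\|g\|_{L^\infty}^{1-i/l}\|g\|_{H^l}^{i/l}\qquad(1\le i\le l-1)
\]
to $g=u-u_\eta$. For every $\varepsilon>0$ this gives $\|D^iu\|_{L^{2l/i}}\le\varepsilon\|u\|_{H^l}^{i/l}+C_\varepsilon$. By H\"older's and Young's inequalities, it follows that $\|P\|_{L^2}\le\varepsilon\|\Delta^{j+1}u\|_{L^2}+C_\varepsilon$ for every $\varepsilon>0$.

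As $m(u)$ is bounded from below and $\|\Delta^ju\|_{L^2}^{j+1}\le\|\Delta^{j+1}u\|_{L^2}^j\|u\|_{L^2}$, the quantity $z:=\|\Delta^ju\|_{L^2}^2$ satisfies $z'+cz^{1+1/j}\le C$. Hence $z(t)\le C(1+(t-t_0)^{-j})$, and the Sobolev embedding completes the proof.
\end{proof}

\end{document}
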